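# The strong Riemann–Hilbert problem without irreducibility, and Birkhoff's reduction problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** An irreducible differential module over $\mathbb C(z)$ with an unramified singular point can be realized on the trivial bundle with poles of minimal order. We remove both hypotheses, at the cost of an excess pole order that is independent of the dimension and is sharp. We also determine all dimensions and Poincaré ranks in which Birkhoff's reduction problem for meromorphic transformations has a positive answer. The answer is negative in every dimension at least four.

## 1. Introduction

Let $M$ be an $n$-dimensional differential module over $\mathbb C(z)$ whose singular points lie in a finite set $S$. A *realization* of $M$ is a basis in which the connection form has no poles outside $S$. Its *Poincaré rank* at $p$ is the order of the pole minus one. For $p\in S$, let $r_p\ge0$ be an integer not smaller than the Katz invariant of $M$ at $p$, and put
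$$\kappa=\sum_{p\in S}(r_p+1)-2 .$$
The strong Riemann–Hilbert problem asks for a realization with Poincaré ranks at most $r_p$, where the $r_p$ are chosen minimal.

### Previous results

Van der Put and Saito [PSa, Theorem 1.11] solve this problem when $M$ is irreducible and has an unramified singular point. This was also obtained by Bolibruch, Malek and Mitschi [BMM], who give further sufficient conditions. Neither hypothesis can simply be omitted ([AB], [PSa, 1.10]).

For arbitrary $M$, the best bound we know is due to Gontsov and Vyugin [GV, Theorem 1 and Remark 2]. If some point is irregular, it suffices to increase one Poincaré rank by $(n-1)\kappa$. If all points are regular singular, it suffices to increase one by $(n-1)(|S|-1)$.

The case $S=\{0,\infty\}$, $r_0=0$, is Birkhoff's reduction problem, which goes back to [Bi]. It concerns the following statement.

> $\mathbf B(n,r)$: every $n$-dimensional system $zy'+A(z)y=0$, with $z^{-r}A$ holomorphic at $\infty$, is meromorphically equivalent at $\infty$ to one in which $A$ is a polynomial of degree at most $r$.

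The reduction is known to exist in these cases:

- **(K1)** $n\le3$ [JLP, Ba1];
- **(K2)** the system is irreducible [Bo1];
- **(K3)** $n\in\{4,5\}$ and the system has exactly two irreducible diagonal blocks [Bo2].

It also exists when the leading matrix has distinct eigenvalues [Tu]. The general problem is stated as open in [BMM, GV]; see also the survey [Ba2]. We know of no later solution. Degree $nr$ is known always to suffice [GV, Corollary 1].

### New results

**Theorem A.** *Let $M$ be arbitrary, and suppose that not all $r_p$ are zero. Let $b_p\ge0$ be integers with $\sum_p b_p=\kappa$, such that $b_p=0$ whenever $r_p=0$. Then $M$ has a realization with Poincaré rank at most $r_p+b_p$ at every $p\in S$.*

*The excess $\kappa$ is optimal. For $S=\{\infty\}$, every $n\ge3$ and every $r_\infty\ge2$, there is an $M$ with no realization of Poincaré rank smaller than $r_\infty+\kappa$.*

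Thus $(n-1)\kappa$ is replaced by $\kappa$. Two special cases, both valid in every dimension, are as follows.

- In Birkhoff's problem, degree $2r$ always suffices.
- Every monodromy representation of $\mathbb P^1\setminus S$ is realized by a regular singular system that is Fuchsian at all points but one, where its Poincaré rank is at most $|S|$. To see this, take $r_p=1$ at that point.

**Theorem B.** *Let $n,r\ge1$. Then $\mathbf B(n,r)$ holds if and only if*
$$n\le3\qquad\text{or}\qquad (n,r)\in\{(4,1),(4,2),(4,3),(5,1)\}.$$

For example, the system with
$$A=\begin{pmatrix}0&1&z^2&1\\0&z^4&1+z^5&z^2\\0&z^2&z^4&1\\0&0&0&0\end{pmatrix}$$
acquires Poincaré rank $4$ at $\infty$ after the change of basis $\operatorname{diag}(1,1,z^{-1},1)$. It is not meromorphically equivalent to any polynomial system of degree at most $4$.

When $\mathbf B(n,r)$ fails, the least degree that always suffices lies between $r+1$ and $2r$. We do not determine it for $r\ge2$. The results (K1)–(K3) are used only in the "if" part of Theorem B.

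## 2. Preliminaries

We use the standard theory in [PSi, Chapters 3 and 6] and [PSa, §1]. The columns of the matrix of an operator are the images of the basis vectors.

Let $K=\mathbb C((t))$, $O=\mathbb C[[t]]$ and $\theta=t\,d/dt$. A lattice $\Lambda$ in a differential module $H$ over $K$ is an *$r$-lattice* if $t^r\theta\Lambda\subset\Lambda$. Let $\tau(\Lambda)$ be the real part of the constant term of the trace of $\theta$ in a basis of $\Lambda$, divided by $\dim H$. This number is independent of the basis.

The Hukuhara–Turrittin–Levelt theorem gives
$$H=\bigoplus_q K(q)\otimes_{\mathbb C}V_q,\qquad \theta(1\otimes v)=q\otimes v+1\otimes C_qv. \tag{1}$$
Here $q$ runs over pairwise non-conjugate elements of $\bigcup_e t^{-1/e}\mathbb C[t^{-1/e}]$, and $C_q\in\operatorname{End}V_q$. The conjugates of the $q$, each counted $\dim V_q$ times, are the *eigenvalues* of $H$. Their largest degree in $1/t$ is the Katz invariant. If $K(q)=\mathbb C((t^{1/e}))$, each Jordan block of $C_q$ may be shifted by any element of $\frac1e\mathbb Z$.

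Let $M_p$ be the formal completion of $M$ at $p$. Choose an $r_p$-lattice $\Lambda_p\subset M_p$ for each $p\in S$, and take the nonsingular lattice at all other points. This defines a vector bundle $E$ on $\mathbb P^1$ with a connection $\nabla:E\to E\otimes\mathcal O(\kappa)$. A realization with Poincaré ranks at most $r_p$ exists exactly when some such $E$ is trivial. The residue theorem gives
$$\mu(E):=\deg E/\operatorname{rk}E=-\sum_{p\in S}\tau(\Lambda_p). \tag{2}$$

Write $E=\bigoplus\mathcal O(d_i)$ with $d_1\le\dots\le d_n$. We call the differences $d_{i+1}-d_i$ the *gaps* of $E$. We use the following familiar observation (compare [AB], [GV, Proposition 1]):
$$d_{i+1}-d_i>\kappa\quad\Longrightarrow\quad F=\bigoplus_{j>i}\mathcal O(d_j)\text{ is }\nabla\text{-stable}. \tag{3}$$
Indeed, the $\mathcal O$-linear map $F\to(E/F)\otimes\mathcal O(\kappa)$ induced by $\nabla$ must vanish. In particular, all gaps are at most $\kappa$ if $M$ is irreducible.

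## 3. Proof of Theorem A

The usual way to trivialize $E$ raises a pole order by the sum of the gaps. We show that, for a suitable lattice, the largest gap is enough.

For $r\ge1$, call an $r$-lattice $\Lambda$ *cyclic* if the linear map induced by $t^r\theta$ on $\Lambda/t\Lambda$ has a cyclic vector. Call a lattice $\Lambda\subset H$ *balanced* if, for every submodule $0\ne H'\ne H$, the lattices $\Lambda'=\Lambda\cap H'$ and $\Lambda''=\Lambda/\Lambda'$ satisfy
$$\tau(\Lambda'')-\tau(\Lambda')<1.$$
A regular singular module has a balanced $0$-lattice: take the eigenvalues of $C_0$ with real parts in $[0,1)$.

**Lemma 1.** *Let $r\ge1$ be an integer. Every $H$ with Katz invariant at most $r$ has a balanced cyclic $r$-lattice.*

*Proof.* **Exponents.** We first recall the classical generalized exponents of an operator. Put $\sigma(q,q')=\deg_{1/t}(q-q')$, with $\sigma(q,q)=0$. Over the Puiseux field $\bar K$, a monic operator factors as
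$$P=(\theta-g_n)\cdots(\theta-g_1).$$
Let $q_i$ be the polar part of $g_i$ and $c_i$ its constant term. Set
$$\lambda_i=c_i+\sum_{j<i}\sigma(q_i,q_j). \tag{4}$$
The pairs $(q_i,\lambda_i)$ are the *exponents* of $P$.

Their multiset is independent of the factorization. To see this, apply the factors successively to $t^s\exp(\int q\,dt/t)$, with $s$ an indeterminate. A factor with $q_i\ne q$ lowers the order by $\sigma(q,q_i)$ and multiplies the leading coefficient by a nonzero constant. A factor with $q_i=q$ preserves the order and multiplies the leading coefficient by $s-\lambda_i$. Thus $P$ determines $\prod_{q_i=q}(s-\lambda_i)$. It follows that the exponents of a right factor of $P$ form a submultiset of those of $P$.

**Construction.** Let $n=\dim H$. Put $w(q)=\frac12\sum_{q'}\sigma(q,q')$, where $q'$ runs over the $n$ eigenvalues of $H$. This function is invariant under conjugation.

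Fix $q$ in (1), and let $h=\dim V_q$. Cut the sequence
$$-\tfrac{h-1}2,\ -\tfrac{h-3}2,\ \dots,\ \tfrac{h-1}2$$
into consecutive segments whose lengths are the sizes of the Jordan blocks of $C_q$. Replace each term by the mean $\nu$ of its segment. The new sequence is an average of permutations of the old one. So its sum is zero, and any $l$ of its terms have sum at most $l(h-l)/2$. The means of different segments differ by at least $1$.

Shift each Jordan block by an integer so that its eigenvalue $\lambda$ satisfies
$$\operatorname{Re}\lambda=w(q)+\nu+\eta,\qquad 0\le\eta<1. \tag{5}$$
Different blocks now have different eigenvalues, so $C_q$ has a cyclic vector $v_q$.

Let $x=\sum_q1\otimes v_q$, and let $P\in K[\theta]$ be its monic minimal annihilator. Over $\bar K$, the vector $x$ has one component for each conjugate $q'$ of each $q$. The minimal annihilator of that component is $\chi_q(\theta-q')$, where $\chi_q$ is the characteristic polynomial of $C_q$. All these operators are right factors of $P$. Hence $P$ has order $n$, and its exponents are exactly the pairs $(q',\lambda)$ with $\lambda$ an eigenvalue of $C_q$, counted with multiplicity.

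Put
$$\Lambda=\bigoplus_{i=0}^{n-1}O\,t^{ri}\theta^ix .$$
All the $g_i$ have order at least $-r$, so the coefficient of $\theta^{n-i}$ in $P$ has order at least $-ri$. Thus $\Lambda$ is an $r$-lattice. It is cyclic, with cyclic vector $x$.

**Balance.** Let $0\ne H'\ne H$ be a submodule of dimension $n'$, and put $n''=n-n'$. Write $P=P'P''$, where $P''$ is the minimal annihilator of $x$ modulo $H'$. Factor $P''$ and $P'$ over $\bar K$, indexing their factors by $I=\{1,\dots,n''\}$ and $J=\{n''+1,\dots,n\}$.

The coefficient bounds above also hold for $P''$. Hence $\Lambda$ has the basis
$$t^{ri}\theta^ix\quad(0\le i<n''),\qquad t^{ri}\theta^{i-n''}P''x\quad(n''\le i<n),$$
and the second group is a basis of $\Lambda'$. Taking traces gives
$$\tau(\Lambda'')-\tau(\Lambda')=\frac1{n''}\sum_{I}\operatorname{Re}c_i-\frac1{n'}\sum_{J}\operatorname{Re}c_i-\frac{rn}2 .$$
Let $\nu_i,\eta_i$ be the numbers attached to $(q_i,\lambda_i)$ by (5). By (4),
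$$\sum_I\operatorname{Re}c_i=X+\sum_I\eta_i,\qquad \sum_J\operatorname{Re}c_i=-X+\sum_J\eta_i,$$
where
$$X=\frac12\sum_{i\in I,\,j\in J}\sigma(q_i,q_j)+\sum_I\nu_i .$$
By construction, $\sum_I\nu_i$ is at most half the number of pairs $(i,j)\in I\times J$ with $q_i=q_j$. Since $\sigma\le r$ and $1\le r$, we get $X\le rn'n''/2$. Therefore
$$\tau(\Lambda'')-\tau(\Lambda')\le\frac1{n''}\sum_I\eta_i-\frac1{n'}\sum_J\eta_i<1.\qquad\square$$

**Lemma 2.** *Let $E=\bigoplus\mathcal O(d_i)$, with $d_1\le\dots\le d_n$, and suppose that its lattice $\Lambda$ at $p$ is a cyclic $r$-lattice. Let $b\ge0$ and $a_1,\dots,a_n$ be integers with*
$$0\le a_{i+1}-a_i\le\min(b,\ d_{i+1}-d_i).$$
*Then $\Lambda$ can be replaced by an $(r+b)$-lattice so that the new bundle is isomorphic to $\bigoplus\mathcal O(d_i-a_i)$.*

*Proof.* Let $t$ be a coordinate on $\mathbb P^1$ vanishing at $p$. Trivialize the summands near $p$ so that maps $\mathcal O(d_j)\to\mathcal O(d_i)$ are the polynomials in $t$ of degree at most $d_i-d_j$. This identifies $\Lambda$ with $O^n$.

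Let $C$ be the reduction of $D=t^r\theta$ modulo $t$, and let $v$ be a cyclic vector of $C$. The coordinates of $e^{sC}v$ are linearly independent entire functions of $s$. So for generic $s$, the Wronskian of the first $i$ coordinates is nonzero for every $i$. Fix such an $s$, and put $y_1=e^{sC}v$ and $y_{i+1}=Dy_i$.

The leading principal minors of $Y=(y_1,\dots,y_n)$ reduce to these Wronskians, so they are units. Hence $Y=Y^-Y^+$ in $\mathrm{GL}_n(O)$, with $Y^-$ lower unitriangular and $Y^+$ upper triangular.

Put $\tilde\Lambda=\bigoplus O\,t^{a_i}y_i$. For $i<n$,
$$t^bD(t^{a_i}y_i)=t^{a_i+b}y_{i+1}+a_it^{a_i+b+r}y_i\in\tilde\Lambda .$$
Also $D(t^{a_n}y_n)\in t^{a_n}\Lambda\subset\tilde\Lambda$. So $\tilde\Lambda$ is an $(r+b)$-lattice.

We can factor $Y^-=GQ$ into lower unitriangular matrices such that, for $i>j$, the entry $G_{ij}$ is a polynomial of degree at most $d_i-d_j$ and $Q_{ij}\in t^{d_i-d_j+1}O$. To do so, solve
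$$G_{ij}+Q_{ij}=Y^-_{ij}-\sum_{j<l<i}G_{il}Q_{lj}$$
by induction on $i-j$.

Since $0\le a_i-a_j\le d_i-d_j$ for $i>j$, both $Y^+$ and $Q$ preserve $\Delta=\bigoplus t^{a_i}O$. Thus $\tilde\Lambda=Y\Delta=G\Delta$. The matrix $G$ is a global automorphism of $E$. It carries the bundle defined by $\Delta$, which is $\bigoplus\mathcal O(d_i-a_i)$, onto the new bundle. $\square$

### Existence

Choose a balanced $r_p$-lattice at each $p\in S$, cyclic whenever $r_p\ge1$. Suppose that a gap of the resulting bundle $E$ exceeds $\kappa$. The $\nabla$-stable subbundle $F$ in (3) then satisfies
$$\mu(F)-\mu(E/F)\ge\kappa+1\ge|S|,$$
because $\sum r_p\ge1$. But (2) and balance give $\mu(F)-\mu(E/F)<|S|$. So all gaps are at most $\kappa$.

Apply Lemma 2 successively at the points with $b_p>0$. Each time, take $a_{i+1}-a_i$ to be the minimum of $b_p$ and the current $i$-th gap. Since $\sum b_p=\kappa$, all gaps become zero. Multiplying one lattice by a power of the local parameter makes the bundle trivial.

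### Optimality

We extend the rank two example in [PSa, 1.10]. Let $n\ge3$ and $r\ge2$, and put $\kappa=r-1$ and $k=n\kappa-1$. Let $M$ be generated by $e$ with the relation $\partial^ne=z^ke$, where $\partial=d/dz$. Its only singular point is $\infty$, with Katz invariant $r-1/n$.

Give the monomial $z^a\partial^je$, for $a\in\mathbb Z$ and $0\le j<n$, the weight $na+kj$. Every integer is the weight of exactly one monomial. The weight of a nonzero element of $M_\infty$ is the largest weight of its monomials. Then $z$ raises weights by exactly $n$, and $\partial$ raises them by exactly $k$. The weights occurring in $M^0=\bigoplus_j\mathbb C[z]\partial^je$ form the semigroup $\langle n,k\rangle$.

Suppose an $R$-lattice $\Lambda$ gives a trivial bundle. Then $R\ge r$ and
$$M_\infty=M^0\oplus z^{-1}\Lambda .$$
The lattice $z^{-1}\Lambda$ is stable under $z^{-1}$ and $z^{1-R}\partial$. These operators lower weights by the coprime positive integers $n$ and $u=n(R-1)-k$.

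Let $\omega$ be the largest weight in $z^{-1}\Lambda$. The largest integer outside $\langle n,u\rangle$ is $(n-1)(u-1)-1$. So every integer at most $\omega-(n-1)(u-1)$ is a weight in $z^{-1}\Lambda$. Being complete, this lattice contains all elements of such weights. It does not contain $e$, and therefore
$$\omega\le(n-1)(u-1)-1.$$

On the other hand, $(n-1)(k-1)-1$ is not a weight in $M^0$. The direct sum decomposition forces $\omega\ge(n-1)(k-1)-1$. Hence $u\ge k$, which says $R\ge2\kappa+1-2/n$. Since $n\ge3$, we obtain $R\ge r+\kappa$. This proves Theorem A. $\square$

## 4. Theorem B: the counterexamples

From now on $\delta=z\,d/dz$, $O_0=\mathbb C[[z]]$ and $O_\infty=\mathbb C[[z^{-1}]]$.

Every meromorphic system at $\infty$ comes from a module $M$ over $\mathbb C(z)$ that is nonsingular on $\mathbb C^*$ and regular singular at $0$. This is a case of the weak Riemann–Hilbert theorem [PSa, Theorem 1.7]. A meromorphic morphism at $\infty$ between two such modules continues to a single-valued morphism on $\mathbb C^*$ with moderate growth at $0$, so it is rational. The local and global categories are therefore equivalent.

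Write $E(L,\Lambda)$ for the bundle defined by a $0$-lattice $L\subset M_0$ and an $r$-lattice $\Lambda\subset M_\infty$. Call $(L,\Lambda)$ a *solution* if this bundle is trivial. Then $\mathbf B(n,r)$ says that every such $M$ of dimension $n$, with Katz invariant at most $r$ at $\infty$, has a solution.

As in Bolibrukh's counterexamples to Hilbert's 21st problem [AB], we use Jordan blocks to restrict the lattices. Let $n=m+2$. Let $M$ have a basis $e_0,\dots,e_{m+1}$ in which $\delta$ has the matrix
$$A=\begin{pmatrix}0&\alpha&1\\0&z^rI_m+B&\beta\\0&0&0\end{pmatrix}.$$
We use two families. In each we also fix a vector $v$, a covector $\xi$ and an integer $h$.

**Family I: $(m-2)r\ge2$.** The matrix $B$ has ones on the superdiagonal, $z^{mr-1}$ in position $(m,1)$, and zeros elsewhere. Put
$$\alpha=(1,0,\dots,0),\quad \beta=(0,\dots,0,1)^T,\quad v=e_m,\quad \xi=e_1^*,\quad h=(m-1)r .$$

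**Family II: $m=2$, $r\ge4$.** Put
$$B=\begin{pmatrix}0&1+z^{r+1}\\z^{r-2}&0\end{pmatrix},\quad \alpha=(1,z^2),\quad \beta=(z^2,1)^T,\quad v=e_1,\quad\xi=e_2^*,\quad h=2 .$$

These families cover exactly the pairs $(n,r)$ excluded in Theorem B.

**Proposition 3.** *In both families, $M$ has Katz invariant $r$ at $\infty$ and has no solution.*

*Proof.* **Step 1: splitting at infinity.** We solve
$$\delta u=\alpha+u(z^r+B),\qquad \delta w+(z^r+B)w+\beta=0$$
for a row $u$ and a column $w$ over $\mathbb C((z^{-1}))$. Put $D_\pm=\pm\delta-z^r$.

In Family I the equations are $u_{i-1}=D_+u_i$, $w_{i+1}=D_-w_i$, and
$$(D_+^m-z^{mr-1})u_m=1,\qquad (D_-^m-z^{mr-1})w_1=1 .$$
In Family II they are $u_2=z^{2-r}(D_+u_1-1)$, $w_1=z^{2-r}(D_-w_2-1)$, and
$$(D_+z^{2-r}D_+-1-z^{r+1})u_1=(2-r)z^{2-r},$$
$$(D_-z^{2-r}D_--1-z^{r+1})w_2=(r-2)z^{2-r}.$$
The operators on the left have leading term $\pm z^{mr}$ in Family I and $z^{r+2}$ in Family II. Their other terms raise the degree in $z$ by less, so the operators are invertible. We obtain $\deg u_m=\deg w_1=-mr$ in Family I, and $\deg u_1=\deg w_2=-2r$ in Family II.

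In both families $\alpha w$ has negative degree, so there is a $\phi$ with $\delta\phi=-\alpha w$. Put
$$\tilde e_i=e_i-u_ie_0\quad(1\le i\le m),\qquad g=e_{m+1}+\sum_{i=1}^m w_ie_i+\phi e_0 .$$
Then $M_\infty=W\oplus U$. Here $W$ has the basis $(\tilde e_i)$, in which $\delta$ has matrix $z^r+B$. The summand $U$ has the basis $e_0,g$, with $\delta e_0=0$ and $\delta g=e_0$. Writing $v_W,v_U$ for the components of $v$, we have
$$v_U\in z^{-mr}O_\infty e_0,\qquad \xi(e_0)=0,\qquad \xi(g)\in z^{-mr}O_\infty . \tag{6}$$

**Step 2: lattices at infinity.** In Family I put $\varepsilon_i=z^{-ri}\tilde e_{m-i}$ for $0\le i<m$. In Family II put $\varepsilon_0=\tilde e_1$ and $\varepsilon_1=z^{-2}\tilde e_2$. Extend to all $i\in\mathbb Z$ by $\varepsilon_{i+m}=z^{-1}\varepsilon_i$, and let $W_s=\prod_{i\ge s}\mathbb C\varepsilon_i$. With $D=z^{-r}\delta$, direct calculation gives
$$(D-1)\varepsilon_i\in\varepsilon_{i+1}+W_{i+2},\qquad v_W=\varepsilon_0,\qquad \xi(W_0)=z^{-h}O_\infty . \tag{7}$$
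In particular, $W_0\oplus O_\infty e_0\oplus O_\infty g$ is an $r$-lattice whose leading matrix is not nilpotent. So the Katz invariant is $r$.

Let $\Lambda$ be any $r$-lattice. The polynomial $p_k(X)=1-(1-X^k)^k$ is divisible by $X^k$ and is congruent to $1$ modulo $(X-1)^k$. On $U$, the operator $D$ lowers degrees by at least $r$. Together with (7), this shows that $p_k(D)$ converges pointwise, as $k\to\infty$, to the projection onto $W$. Lattices are closed, so
$$\Lambda=(\Lambda\cap W)\oplus(\Lambda\cap U).$$

Take an element of $\Lambda\cap W$ with the smallest leading index $s$. Applying powers of $D-1$ produces every larger leading index, so $\Lambda\cap W=W_s$. Thus, for some integers $a,b$ and some series $\psi$,
$$\Lambda=W_s\oplus z^aO_\infty e_0\oplus z^bO_\infty(g+\psi e_0).$$
Apply $z^{-r}(\delta-b)$ to $z^b(g+\psi e_0)$. The result is $z^{b-r}(1+\delta\psi)e_0$, which must lie in $\Lambda$. Since $\delta\psi$ has no constant term,
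$$b\le a+r. \tag{8}$$

**Step 3: lattices at zero.** The matrix $A(0)$ is strictly upper triangular, with ones on the superdiagonal. Write $A=\sum A_iz^i$. The recursion
$$(l+\operatorname{ad}A(0))G_l=-\sum_{i=1}^lA_iG_{l-i},\qquad G_0=I,$$
defines a formal matrix $G=\sum G_lz^l$. Its columns $f_0,\dots,f_{m+1}$ form a basis in which $\delta$ has matrix $A(0)$. The matrix $G$ has the same block triangular shape as $A$. In Family II its middle block is congruent to $I$ modulo $z^{r-2}$, because the middle block of $A$ is constant modulo $z^{r-2}$.

Let $V=\bigoplus\mathbb Cf_i$, and let $L$ be a $0$-lattice. Decomposing into generalized eigenspaces of $\delta$ gives $L=\prod_lz^lV_l$, where the $V_l$ are increasing $A(0)$-stable subspaces of $V$. The only nonzero stable subspaces are $\langle f_0,\dots,f_i\rangle$. Hence
$$L=\bigoplus z^{k_i}O_0f_i,\qquad k_0\le\dots\le k_{m+1}.$$

**Step 4: the contradiction.** Suppose $E=E(L,\Lambda)$ is trivial. Then $E(-1)$ and $E^*(-1)$ have no nonzero sections. For vectors and covectors with Laurent polynomial coordinates in the basis $(e_i)$, this says:

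- **(a)** no nonzero vector lies in $L\cap z^{-1}\Lambda$;
- **(b)** no nonzero covector maps $L$ into $O_0$ and $\Lambda$ into $z^{-1}O_\infty$.

Apply (a) to $z^{k_0}e_0$ and (b) to $z^{-k_{m+1}}e_{m+1}^*$. Together with (8), this gives
$$a\le k_0\le\dots\le k_{m+1}\le b\le a+r .$$

There are integers $x\le b$ and $y\ge a$ such that
$$z^xv\in L,\qquad \xi(L)\subset z^yO_0,\qquad x-y\le h-2. \tag{9}$$
In Family I take $x=b$ and $y=a$; then $x-y\le r\le(m-1)r-2$. In Family II put $j=r-2$, and take
$$x=\max(k_1,k_2-j),\qquad y=\min(k_1+j,k_2).$$
The two inclusions follow from the shape of $G$. Also $x\le y$, because $0\le k_2-k_1\le r\le2j$.

By (6), $z^xv_U\in z^{-1}\Lambda$, since $x-mr<a$. So (a) forces $z^{x+1}\varepsilon_0\notin W_s$, and therefore $W_s\subset z^{x+1}W_0$. Now (7) and (9) give
$$z^{-y}\xi(W_s)\subset z^{x+1-y-h}O_\infty\subset z^{-1}O_\infty .$$
By (6) we also have
$$z^{-y}\xi(\Lambda\cap U)\subset z^{b-y-mr}O_\infty\subset z^{-1}O_\infty .$$
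Thus $z^{-y}\xi$ contradicts (b). $\square$

## 5. Theorem B: the positive cases

We keep the general setting of §4, in which $\kappa=r$. By (3), every bundle $E(L,\Lambda)$ attached to an irreducible module has gaps at most $r$.

### Standard lattices

A *type* at $0$ or $\infty$ consists of a conjugacy class of $q$, with ramification index $e$, and a class in $\mathbb C/\frac1e\mathbb Z$. Types correspond to simple formal modules, and such a module has dimension $e$.

Choose a complex representative for each type, and require the eigenvalues of the $C_q$ in (1) to be these representatives. Then $V_q$ is a sum of prescribed generalized eigenspaces of $\theta-q$, and it is an exact functor of the module. For each module $N$ we obtain *standard lattices* $\mathcal L_0(N)$ and $\mathcal L_\infty(N)$, of the form $\bigoplus\mathbb C[[t^{1/e}]]\otimes V_q$. They are a $0$-lattice and an $r$-lattice respectively.

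Let $\deg N$ be the degree of the bundle they define. Shifting one representative by $1/e$ lowers $\deg N$ by the multiplicity of that type in $N$.

Call the choice of representatives *matched* if, for every unramified $q$, the representatives at $\infty$ are the negatives of those at $0$. By (2), a matched choice gives degree zero to every one-dimensional module.

**Lemma 4.** *Let $N_1,\dots,N_l$ be the successive factors of a composition series of $M$, with $N_1$ a submodule. Suppose they have solutions $(L_i,\Lambda_i)$ such that:*

1. *for each $i<j$ there is an integer $c$ with $L_i\supset z^c\mathcal L_0(N_i)$ and $L_j\subset z^c\mathcal L_0(N_j)$;*
2. *there is an integer $a$ with $z^a\mathcal L_\infty(N_i)\subset\Lambda_i\subset z^{a+r}\mathcal L_\infty(N_i)$ for all $i$.*

*Then $M$ has a solution.*

*Proof.* At each of $0$ and $\infty$, split the induced filtrations of the vector spaces $V_q$. This identifies $M_p$ with $\bigoplus(N_i)_p$ as a vector space. The operator $\delta$ becomes block upper triangular. Its off-diagonal blocks are linear maps $(N_j)_p\to(N_i)_p$, for $i<j$, that preserve the standard lattices.

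By the two hypotheses, $\bigoplus L_i$ is a $0$-lattice and $\bigoplus\Lambda_i$ is an $r$-lattice. The resulting bundle is an iterated extension of trivial bundles. It is trivial because $H^1(\mathbb P^1,\mathcal O)=0$. $\square$

An irreducible two-dimensional module has at $\infty$ either one ramified type, or two unramified types with different $q$. Otherwise it would be a twist of a regular singular module on $\mathbb C^*$, and hence reducible.

**Lemma 5.** *Let $N$ be irreducible. Suppose that $\dim N=2$ and $r\le3$, or that $\dim N=3$ and $r=1$. Then there are a matched choice, an integer $a$ and a solution $(L,\Lambda)$ for $N$ such that*
$$z^{a+r}\mathcal L_0\subset L\subset z^a\mathcal L_0,\qquad z^a\mathcal L_\infty\subset\Lambda\subset z^{a+r}\mathcal L_\infty . \tag{10}$$

*Proof.* Some matched choice gives $|\deg N|\le1$. Indeed, a ramified type in $N$ has multiplicity one, so if there is one we can reach any degree. Otherwise $\deg N=\sum_\lambda m_\lambda\lambda$, where $\lambda$ runs over the representatives at $0$, and $m_\lambda$ is the multiplicity of $-\lambda$ at $\infty$ minus that of $\lambda$ at $0$. If all $m_\lambda$ vanish, the degree is zero. If not, we can change it by any multiple of some $m_\lambda$ with $1\le|m_\lambda|\le3$.

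**Dimension three, $r=1$.** Every $0$-lattice or $1$-lattice has a sublattice and a superlattice of the same kind with quotient of length one. They come from an invariant hyperplane and an invariant line of the leading matrix. We can therefore choose such pairs $L^-\subset L^+$ and $\Lambda^-\subset\Lambda^+$ so that $(\mathcal L_0,\mathcal L_\infty)$ equals
$$(L^+,\Lambda^+),\qquad(L^+,\Lambda^-),\qquad\text{or}\qquad(L^-,\Lambda^-),$$
according as $\deg N$ is $1$, $0$ or $-1$.

The bundles $E^\pm=E(L^\pm,\Lambda^\pm)$ have degree $\pm1$ and gaps at most $1$. Thus $E^\pm\cong\mathcal O^2\oplus\mathcal O(\pm1)$. In particular $h^0(E^+(-1))=1$ and $h^0(E^-(-1))=0$.

The degree zero bundles $E(L^+,\Lambda^-)$ and $E(L^-,\Lambda^+)$ lie in $E^+$ and intersect in $E^-$. So at least one of them has no nonzero section after twisting by $\mathcal O(-1)$, and that one is trivial. In every case it satisfies (10) with $a=0$ or $a=-1$.

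**Dimension two.** For a line $F\subset N$, put $\gamma(F,E)=2\deg(F\cap E)-\deg E$. The gap of $E$ is $\max_F\gamma(F,E)$. If $\gamma(F,E)=0$ for some $F$, then $E$ is an extension of two line bundles of equal degree, so its gap is zero.

*Unramified case.* Write $E(\mathcal L_0,\mathcal L_\infty)=\mathcal O(d_1)\oplus\mathcal O(d_2)$ with $d_1\le d_2$. Then $d_1\le0\le d_2$ and $d_2-d_1\le r$. We have $\mathcal L_\infty=O_\infty f_1\oplus O_\infty f_2$, where each $f_i$ spans a formal submodule. Number them so that $f_1$ does not span the fibre of $\mathcal O(d_2)$ at $\infty$. Take
$$L=\mathcal L_0,\qquad \Lambda=z^{-d_1}O_\infty f_1\oplus z^{-d_2}O_\infty f_2 .$$
The new bundle has degree zero, and so does its line subbundle determined by $\mathcal O(d_2)$. It is therefore trivial, and (10) holds with $a=-d_2$.

*Ramified case.* As the representative of the ramified type varies, the standard lattices at $\infty$ form a chain with successive quotients of length one. This chain is stable under multiplication by powers of $z$. So it suffices to find a $0$-lattice $L$, with $z^r\mathcal L_0\subset L\subset\mathcal L_0$, that gives gap zero together with some member of the chain. Then (10) holds with $a=0$ for a suitable representative.

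Combine $\mathcal L_0$ with two consecutive members of the chain. Each $\gamma(F,\cdot)$ differs by $\pm1$ between the two resulting bundles. We may therefore call them $E$ and $E'$, with gaps $g$ and $g+1$. If $g=0$ we are done, so assume $g\ge1$. Choose $F$ with $\gamma(F,E')=g+1$. Then $\gamma(F,E)=g$.

Choose a basis $f_1,f_2$ of $\mathcal L_0$ in which $\delta$ has a constant upper triangular matrix. Let $x=\phi_1f_1+\phi_2f_2$ generate the lattice of $F\cap E$ at $0$, and put $j=\operatorname{ord}_0\phi_2$.

By irreducibility, $\nabla$ induces a nonzero map from $F\cap E'$ to $(E'/(F\cap E'))\otimes\mathcal O(r)$. This map is a section of a line bundle of degree $r-g-1$. At $0$ it is given by $x\wedge\delta x$, which is divisible by $z^j$. Hence $j\le r-g-1$, and
$$d:=g+2j\le2r-3\le r .$$

Put $L=O_0f_1\oplus z^dO_0f_2$. Replacing $\mathcal L_0$ by $L$ lowers $\deg E$ by $d$ and $\deg(F\cap E)$ by $d-j$. The new value of $\gamma$ is $g+2j-d=0$, as required. $\square$

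### End of the proof of Theorem B

By (K1)–(K3), we may assume that $(n,r)$ is one of $(4,1),(4,2),(4,3),(5,1)$, and that $M$ has at least three composition factors. There are three cases.

**All factors have dimension one.** Apply Lemma 4 to the standard lattices of a matched choice.

**Exactly one factor $N$ has dimension greater than one.** Lemma 5 applies to $N$. Give each factor before $N$ the solution $(z^a\mathcal L_0,z^a\mathcal L_\infty)$. Give each factor after $N$ the solution $(z^{a+r}\mathcal L_0,z^{a+r}\mathcal L_\infty)$. By (10), Lemma 4 applies.

**The factors $N,N',N''$ have dimensions $2,2,1$, in some order, and $r=1$.** Here every degree zero bundle $E(L,\Lambda)$ attached to a factor is trivial, since its gap is at most $1$. Start with a matched choice whose representatives at $0$ have real parts in $[0,1)$. Then $\deg N''=0$.

Suppose first that $N$ and $N'$ have different sets of types at $\infty$. Each then has a type that the other lacks, and at least one of these two types does not occur in $N''$. Say that the type $T$ occurs only in $N$. Shift a type of $N'$ at $\infty$ that does not occur in $N''$ to make $\deg N'=0$. Then shift $T$ to make $\deg N=0$. Lemma 4 applies to the standard lattices.

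Suppose instead that $N$ and $N'$ have the same types at $\infty$. Their contributions at $\infty$ to (2) agree, so $|\deg N-\deg N'|\le1$. Shift a common type at $\infty$ that does not occur in $N''$ to make $\deg N'=0$. If now $\deg N=\pm1$, replace $\mathcal L_\infty(N)$ by a smaller or larger $1$-lattice, with quotient of length one, so that the degree becomes zero. Lemma 4 applies with $c=0$ and $a\in\{0,-1\}$.

This proves the "if" part of Theorem B. Proposition 3 proves the "only if" part. $\square$

## References

[AB] D. V. Anosov, A. A. Bolibruch, *The Riemann–Hilbert Problem*, Vieweg, 1994.

[Ba1] W. Balser, Meromorphic transformation to Birkhoff standard form in dimension three, *J. Fac. Sci. Univ. Tokyo Sect. IA Math.* 36 (1989), 233–246.

[Ba2] W. Balser, Birkhoff's reduction problem, *Russian Math. Surveys* 59 (2004), 1047–1059.

[Bi] G. D. Birkhoff, Equivalent singular points of ordinary linear differential equations, *Math. Ann.* 74 (1913), 134–139.

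[BMM] A. A. Bolibruch, S. Malek, C. Mitschi, On the generalized Riemann–Hilbert problem with irregular singularities, *Expo. Math.* 24 (2006), 235–272; arXiv:math/0410483.

[Bo1] A. A. Bolibrukh, On analytic transformation to Birkhoff standard form, *Trudy Mat. Inst. Steklov.* 203 (1994).

[Bo2] A. A. Bolibrukh, Meromorphic transformation to the Birkhoff standard form in small dimensions, *Proc. Steklov Inst. Math.* 225 (1999), 78–86.

[GV] R. R. Gontsov, I. V. Vyugin, Some addition to the generalized Riemann–Hilbert problem, *Ann. Fac. Sci. Toulouse Math.* (6) 18 (2009), 561–576; arXiv:0804.0609. We use the numbering of the arXiv version.

[JLP] W. B. Jurkat, D. A. Lutz, A. Peyerimhoff, Birkhoff invariants and effective calculations for meromorphic linear differential equations I, *J. Math. Anal. Appl.* 53 (1976), 438–470.

[PSa] M. van der Put, M.-H. Saito, Moduli spaces for linear differential equations and the Painlevé equations, *Ann. Inst. Fourier* 59 (2009), 2611–2667.

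[PSi] M. van der Put, M. F. Singer, *Galois Theory of Linear Differential Equations*, Springer, 2003.

[Tu] H. L. Turrittin, Reduction of ordinary differential equations to the Birkhoff canonical form, *Trans. Amer. Math. Soc.* 107 (1963), 485–507.
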